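\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathcal Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\osc}{\operatorname{osc}}

\title{\Large\bf Second and third order Sobolev estimates for (weighted)
$p$-harmonic functions with large $p$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension, $p$-harmonic functions belong to
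$W^{2,2}_{\loc}$ once $p$ is large enough. In fact they belong to
$W^{2,3-\varepsilon}_{\loc}\cap W^{3,6/5-\varepsilon}_{\loc}$ for
$p\ge p_0(n,\varepsilon)$, and the numbers $3$ and $6/5$ cannot be increased.
The same holds on smooth weighted Riemannian manifolds.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and $1<p<\infty$. A function $u\in W^{1,p}_{\loc}(\Omega)$ in a
domain $\Omega\subset\R^n$ is $p$-harmonic if
\[
\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0
\]
in the weak sense. Such a function has a H\"older continuous gradient
\cite{Di,To} and is smooth where $\nabla u\ne0$. It is an old question whether
its second derivatives are square integrable across the critical set.

In the plane the answer is yes. For $p>2$, Iwaniec--Manfredi \cite{IM} found the
optimal class $C^{1,\alpha_p}_{\loc}\cap W^{3,q}_{\loc}$,
$1\le q<2/(2-\alpha_p)$, where
\begin{equation}\label{alphap}
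\alpha_p=\frac16\Big(\frac p{p-1}+\sqrt{1+\frac{14}{p-1}+\frac1{(p-1)^2}}\Big)
\longrightarrow\frac13\qquad\text{as }p\to\infty .
\end{equation}
For $n\ge3$, Manfredi--Weitsman \cite{MW} obtained $u\in W^{2,2}_{\loc}$ when
$p<3+\frac2{n-2}$. By the work of Dong--Peng--Zhang--Zhou \cite{DPZZ} and Sarsa
\cite{Sa}, one has more generally
\begin{equation}\label{known}
|\nabla u|^{\frac{p-\gamma}2}\nabla u\in W^{1,2}_{\loc}
\qquad\text{for }\gamma<3+\frac{p-1}{n-1}.
\end{equation}
Liu--Zhang--Zhou \cite{LZZ} carried \eqref{known} over to $\ln w$, for positive
(weighted) $p$-harmonic functions $w$ on manifolds with a curvature-dimension
bound. They pointed out that $W^{2,2}_{\loc}$-regularity is unknown for
$p\ge3+\frac2{n-2}$, even in $\R^n$.

Recently Kim \cite{Ki} enlarged these ranges by an explicit positive amount. In
dimension three he reached every $p$, conditionally on an estimate from a
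manuscript of Jin. Further three-dimensional results, including
$u\in W^{3,1+\eta}_{\loc}$ with some $\eta=\eta(p)>0$, appear in
\cite[Section 5]{ST}. For $n\ge4$ and large $p$, we know of no earlier result
which gives even the existence of weak second derivatives.

In this paper we answer the question for all large $p$ in every dimension. The
exponents we obtain are asymptotically those of the plane.

\begin{thm}\label{thm1}
Let $n\ge2$ and $m\ge2$ be integers, let $q\ge1$, and let
\begin{equation}\label{range}
\sigma>\max\{0,\ 3(m-1)q-6\}.
\end{equation}
There is $p_0=p_0(n,m,q,\sigma)$ such that, if $p_0\le p<\infty$ and $u$ is
$p$-harmonic in $\Omega\subset\R^n$, then
\begin{equation}\label{main}
\int_{B(z,r)\cap\{\nabla u\ne0\}}|\nabla u|^{\sigma-q}|\nabla^mu|^q\,dx
\le C(n,p,m,q,\sigma)\,r^{n-(m-1)q}\sup_{B(z,2r)}|\nabla u|^\sigma
\end{equation}
for every ball $B(z,2r)\Subset\Omega$.

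Consequently, for $0<\varepsilon<1/5$ there is $p_0(n,\varepsilon)$ such that,
for $p\ge p_0(n,\varepsilon)$,
\begin{equation}\label{reg}
u\in W^{2,3-\varepsilon}_{\loc}\cap W^{3,\frac65-\varepsilon}_{\loc}
\qquad\text{and}\qquad
|\nabla u|^{\frac{p-\gamma}2}\nabla u\in W^{1,2}_{\loc}
\quad\text{for all }\gamma\le p+2-\varepsilon .
\end{equation}
In particular $u\in W^{2,2}_{\loc}$.
\end{thm}

To see that the range is sharp, take the homogeneous planar solution of degree
$1+\alpha_p$ from \cite{Ar,IM} and add $n-2$ dummy variables. The integral in
\eqref{main} is then finite only if $\sigma\alpha_p>(m-1)q-2$. By
\eqref{alphap}, the right-hand side of \eqref{range} cannot be lowered, and none
of the numbers $3$, $\frac65$ and $p+2$ in \eqref{reg} can be raised by a fixed
amount.

The result extends to a smooth weighted manifold
$(M^n,g,d{\rm vol}_h=e^{-h}d{\rm vol}_g)$, with the same $p_0$. There a function
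$w$ is weighted $p$-harmonic if
$\operatorname{div}(e^{-h}|\nabla w|^{p-2}\nabla w)=0$ weakly.

\begin{thm}\label{thm2}
Let $0<\varepsilon<1/5$, $p\ge p_0(n,\varepsilon)$ and
$\gamma\le p+2-\varepsilon$. Every weighted $p$-harmonic function in a domain
$\Omega\subset M^n$ satisfies \eqref{reg}. Moreover, for each compact
$K\subset M^n$ there is $r_0=r_0(K,g,h,p,\varepsilon)>0$ such that every positive
weighted $p$-harmonic function $w$ in $\Omega$ satisfies
\begin{equation}\label{lnw}
\frac1{{\rm vol}_h(B(z,r))}\int_{B(z,r)}
\big|\nabla[|\nabla\ln w|^{\frac{p-\gamma}2}\nabla\ln w]\big|^2\,d{\rm vol}_h
\le\frac{C(n,p,\gamma,\varepsilon)}{r^{p-\gamma+4}}
\end{equation}
whenever $z\in K$, $r\le r_0$ and $B(z,4r)\Subset\Omega$. The choice $\gamma=p$
bounds $\nabla^2\ln w$ in $L^2$.
\end{thm}

The main geometric step also gives a statement for $p=\infty$.

\begin{thm}\label{thm3}
The critical set of a nonconstant $\infty$-harmonic function in a domain of
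$\R^n$ has Hausdorff dimension at most $n-2$.
\end{thm}

The proof does not estimate any integral directly. We study limits, as
$p\to\infty$, of the graphs $\{(x,u,\nabla u)\}$, and proceed as follows.
\begin{enumerate}
\item[(i)] We use two functions $P$ and $R$ of $(x,u,\nabla u)$ which are
constant on Aronsson's homogeneous planar solutions \cite{Ar}. Each satisfies a
maximum principle outside a singular set, and each controls the other on that
set. The set where their maximum is attained contains a full streamline of
Aronsson's solution; see Lemma \ref{contact}.
\item[(ii)] The two ends of this streamline point in independent directions.
This bounds by $n-2$ the dimension of the set of critical points of finite
positive order; see Lemma \ref{dimension}. It is the crucial step. The same
streamlines show that the gradient vanishes at critical points to order almost
$1/3$; see Lemma \ref{decay}.
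\item[(iii)] By (ii), for large $p$ the critical set can be covered by balls
whose rescaled contributions to \eqref{main} add up to less than one half of the
best constant; see Lemma \ref{cover}. Absorbing them proves \eqref{main}. No
unique continuation for finite $p$ is needed.
\end{enumerate}
Comparing a gradient with that of a model solution is a classical device; see
for instance \cite{Kr,Va}. The propagation in (i) rests on Bony's theorem
\cite{Bo}. Step (ii) follows the scheme of Federer's dimension reduction
\cite{Fe2,Wh}. The passage from the size of a singular set to integral estimates
is in the spirit of Cheeger--Naber \cite{CN}. The anisotropic scaling in the
appendix is due to Evans--Savin \cite{ES}, and is also used in \cite{MWZ,OA}.

Besides classical results, Theorems \ref{thm1} and \ref{thm2} use one theorem
from the recent preprint of Ma--Wang--Zhu \cite{MWZ}, stated below as Lemma
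\ref{mwz}. Theorem \ref{thm3} uses the $C^{1,\alpha}$-regularity of
$\infty$-harmonic functions \cite{ES,OA}.

Finally, we say what is not proved here. The number $p_0$ comes from compactness
and is not explicit. For $n\ge4$ the $W^{2,2}_{\loc}$ question therefore stays
open on a bounded interval of exponents. Our constants depend on $p$. The radius
$r_0$ depends on the local geometry, and not only on a Ricci lower bound as in
\cite{LZZ}.

\section{Preliminaries}

We write $B_r=B(0,r)$. Except in the proof of Theorem \ref{thm2}, balls and
derivatives are Euclidean. Fix $n,p,m$. For small $\delta\ge0$, let
$\mathcal S_\delta$ be the class of functions $u$ in $B_2$, with $u(0)=0$ and
$|\nabla u|\le1$, which are weighted $p$-harmonic for some smooth $g$ and $h$
satisfying
\begin{equation}\label{close}
\|g-g_{\R^n}\|_{C^{m+1}(B_2)}+\|\nabla h\|_{C^m(B_2)}\le\delta .
\end{equation}
The $C^{1,\alpha}$-estimates of \cite{Di,To} and Schauder theory give the
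following.

\begin{lem}\label{classical}
The class $\mathcal S_\delta$ is precompact in $C^1_{\loc}(B_2)$, and limits
along which $\delta\to0$ are $p$-harmonic. For $u\in\mathcal S_\delta$ and
$\lambda>0$ one has $|\nabla^mu|\le C(n,p,m,\lambda)$ in
$B_1\cap\{|\nabla u|\ge\lambda\}$.
\end{lem}

The next result is \cite[Theorem 1.1]{MWZ}. It is stated there for $n\ge3$, and
the case $n=2$ follows by adding a variable.

\begin{lem}\label{mwz}
For every $B>0$ there is $p(n,B)$ such that, if $p\ge p(n,B)$, every $p$-harmonic
function in $\R^n$ with $|u(x)|\le C(1+|x|^{1+B/(p-1)})$ for some $C$ is affine.
\end{lem}

We also use Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo}. Let $\Z$ be a relatively
closed subset of an open set in a Euclidean space, and let $\X$ be a smooth
vector field on that open set. Suppose that $\X f(\xi)=0$ whenever $f$ is smooth
and $f|_\Z$ has a local maximum at $\xi$. Then every integral curve of $\X$ which
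meets $\Z$ lies in $\Z$.

Next let $u$ be $p$-harmonic. At a point where $\nabla u\ne0$ put
\[
\nu=\frac{\nabla u}{|\nabla u|},\qquad H=\nabla^2u,\qquad
H\nu=|\nabla u|(a\nu+b)\quad\text{with }b\perp\nu ,
\]
and let $v_1,\dots,v_{n-1}$ be an orthonormal basis of $\nu^\perp$. The equation
reads
\begin{equation}\label{trace}
\sum_iHv_i\cdot v_i=-(p-1)a|\nabla u| .
\end{equation}
Set $\LL f=\Delta f+(p-2)\nabla^2f\,\nu\cdot\nu+2(p-2)\,b\cdot\nabla f$.
Differentiating $\Delta u+(p-2)H\nu\cdot\nu=0$ gives $\LL(\nabla u)=0$. Also
$\LL u=0$ and $\LL x=2(p-2)b$. Hence, for a smooth function $\Psi(x,t,\zeta)$ on
$\R^n\times\R\times\R^n$,
\begin{equation}\label{chain}
\LL[\Psi(x,u,\nabla u)]=(p-1)\,d^2\Psi[V_\nu]+\sum_id^2\Psi[V_{v_i}]
+2(p-2)\,d\Psi[(b,0,0)],
\end{equation}
where $V_v=(v,\nabla u\cdot v,Hv)$. In particular, by \eqref{trace}, if $p\ge n$
then
\begin{equation}\label{logv}
\LL\ln|\nabla u|=(p-2)|b|^2-(p-1)a^2+\sum_{i,k}\frac{(Hv_i\cdot v_k)^2}{|\nabla u|^2}
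\ge(p-2)|b|^2 .
\end{equation}

A point $\xi=(x,t,\zeta)$ will be called a \emph{jet}, and
$\G(u)=\{(x,u(x),\nabla u(x))\}$ the \emph{graph} of $u$. Sets converge in the
sense of Kuratowski. Thus $\G_j\to\G$ means that every point of $\G$ is a limit
of points $\xi_j\in\G_j$, and that every cluster point of such a sequence lies in
$\G$. Every sequence of sets has a convergent subsequence. If a continuous
function has a strict local maximum on $\G$ at $\xi$, and the $\G_j$ are closed
near $\xi$, then it has local maxima on $\G_j$ at points $\xi_j\to\xi$.

\begin{defn}
A \emph{limit solution} in $\Omega$ is a limit $\G$, in
$\Omega\times\R\times\R^n$, of graphs of $p_j$-harmonic functions $u_j$ with
$p_j\to\infty$. We require that on each compact subset of $\Omega$ the $u_j$ are
eventually defined, are bounded in $C^1$, and converge uniformly. Their limit is
denoted by $u$.
\end{defn}

Over each $x\in\Omega$ there is at least one jet of $\G$, and all such jets have
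$t=u(x)$. The class of limit solutions is invariant under rigid motions and under
$u\mapsto\lambda_1u(\lambda_2\,\cdot)+\lambda_3$. By a diagonal argument it is
closed under locally bounded limits. Put
\[
L(z,r)=\max\{|\zeta|:(x,t,\zeta)\in\G,\ |x-z|\le r\}.
\]
Comparison of $u_j$ with its translates shows that $|\nabla u_j|$ obeys the
maximum principle. Hence $L(z,r)$ is attained over $\partial B(z,r)$. Also
$|u-u(z)|\le rL(z,r)$ in $\overline B(z,r)$.

For a jet with $\zeta\ne0$ write $\nu=\zeta/|\zeta|$. Given $b\perp\nu$, we
denote by $\dot\Psi$ and $\ddot\Psi$ the first two derivatives of $\Psi$ at $s=0$
along the \emph{test curve}
\begin{equation}\label{curve}
s\mapsto(x+s\nu+s^2b,\ t+s|\zeta|,\ \zeta+s|\zeta|b).
\end{equation}
The equation passes to the limit in the following form.

\begin{lem}\label{maxp}
Let $\G=\lim\G(u_j)$ be a limit solution and let $\xi\in\G$ have $\zeta\ne0$. Let
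$\Psi$ be smooth near $\xi$, with $\Psi_{\zeta\zeta}(\xi)$ positive definite.
Suppose that $\Psi$ has local maxima on $\G(u_j)$ at points $\xi_j\to\xi$, or
that it has a local maximum on $\G$ at $\xi$. Then there is $b\perp\nu$ such that
\[
\dot\Psi=0\qquad\text{and}\qquad\ddot\Psi\le0\qquad\text{at }\xi .
\]
\end{lem}

\begin{proof}
Subtracting $|\cdot-\xi|^4$ from $\Psi$ reduces the second case to the first. At
$\xi_j$ we have $d\Psi[V_\nu]=0$, and the expression \eqref{chain} is
nonpositive. Moreover $d^2\Psi[V_v]\ge C^{-1}|Hv|^2-C$ for unit vectors $v$, and
$|b|\le C|H\nu|$. Dividing \eqref{chain} by $p_j-1$, we get
\[
|H\nu|^2+\frac1{p_j-1}\sum_i|Hv_i|^2\le C .
\]
So $b$ converges along a subsequence, and \eqref{trace} gives
$|a|\le Cp_j^{-1/2}$. Therefore $V_\nu$ tends to the velocity of \eqref{curve},
while $2\frac{p_j-2}{p_j-1}(b,0,0)$ tends to its acceleration. Since
$d^2\Psi[V_{v_i}]\ge-C$, the lemma follows.
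\end{proof}

\section{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

For a limit solution, define the \emph{order} of a point $z$ by
\[
\alpha(z)=\sup\{\alpha\ge0:\ L(z,r)=O(r^\alpha)\text{ as }r\to0\}\in[0,\infty].
\]
Theorem \ref{thm1} will be deduced from the following two lemmas.

\begin{lem}\label{dimension}
For every limit solution, the set $\{z:0<\alpha(z)<\infty\}$ has Hausdorff
dimension at most $n-2$.
\end{lem}

\begin{lem}\label{decay}
For $0<\alpha_0<1/3$ there are $C$ and $p_1$, depending only on $n$ and
$\alpha_0$, with the following property. If $p\ge p_1$ and $u$ is $p$-harmonic in
$B_1$, with $|\nabla u|\le1$ and $\nabla u(0)=0$, then
$|\nabla u(x)|\le C|x|^{\alpha_0}$ in $B_1$.
\end{lem}

To prove them we introduce the functions $P$ and $R$. Fix $\alpha>0$ and put
$\kappa=1+\alpha$ and $A=\kappa^{-1-\alpha/2}$. For a jet with $x\ne0$ and
$\zeta\ne0$ let
\[
\ell=\frac{\ln|\zeta|}\alpha,\qquad c=x\cdot\nu,\qquad
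y=\frac{x-c\nu}{\sqrt\alpha},\qquad J=\frac{x\cdot\zeta-\kappa t}{\alpha|\zeta|},
\]
and
\begin{equation}\label{DEY}
\begin{aligned}
D&=\frac1\alpha\Big(|x|^2-\frac{c^2}\kappa\Big)=|y|^2+\frac{c^2}\kappa,\\
E&=\frac1\alpha\Big(|x|^2-\frac{\kappa t^2}{|\zeta|^2}\Big)
   =D+\frac{J(2c-\alpha J)}\kappa,\\
Y&=\frac1\alpha\Big(|x|^2-\frac{\kappa^2t^2}{|\zeta|^2}\Big)
   =|y|^2+J(2c-\alpha J).
\end{aligned}
\end{equation}
Define
\begin{equation}\label{PR}
P=\ell-\tfrac12\ln D,\qquad\text{and}\qquad
R=\ell-\tfrac12\ln E\quad\text{where }Y\ge0 .
\end{equation}
The function $R$ depends on $\zeta$ only through $\ell$, and
$\partial R/\partial\ell=Y/E$. Where $|x||\zeta|<\kappa|t|$, we define $R$ by
replacing $|\zeta|$ with $\kappa|t|/|x|$ in \eqref{PR}. Then
\begin{align}
e^{\alpha R}&\ge\frac{|t|}{A|x|^\kappa},
 &&\text{with equality if }|x||\zeta|\le\kappa|t|,\label{Rval}\\
R&\ge\ell-\tfrac12\ln(|x|^2/\alpha),
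 &&\text{with strict inequality if }t\ne0.\label{Rgrad}
\end{align}
When $|x|=1$ we have $\kappa D=1+(1-c^2)/\alpha$, and so
$|c|(\kappa D)^{\alpha/2}\le|c|e^{(1-c^2)/2}\le1$. By scaling,
\begin{equation}\label{radial}
|x\cdot\zeta|\le\kappa A|x|^\kappa e^{\alpha P}.
\end{equation}

The functions $e^{\alpha P}$, $e^{\alpha R}$ and
$\Theta=\max\{e^{\alpha P},e^{\alpha R}\}$ extend continuously to all jets with
$x\ne0$, and they depend continuously on $\alpha$. They are homogeneous of degree
one in $(t,\zeta)$, and invariant under
\begin{equation}\label{scale}
(x,t,\zeta)\mapsto(\lambda x,\lambda^\kappa t,\lambda^\alpha\zeta),\qquad\lambda>0 .
\end{equation}
Both $D$ and $E$ (the latter where $Y\ge0$) lie between $|x|^2/\kappa$ and
$|x|^2/\alpha$. Hence
\begin{equation}\label{compare}
\alpha^{\alpha/2}|\zeta|\le|x|^\alpha\Theta
\le\kappa^{\alpha/2}\max\{|\zeta|,\kappa|t|/|x|\}.
\end{equation}

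\begin{lem}\label{ident}
In \eqref{curve} write $b=\sqrt\alpha\,\beta$, and put $\chi=y\cdot\beta-1$ and
$\Gamma=|y|^2|\beta|^2-2y\cdot\beta+1\ge0$. Then $\dot\ell=0$,
$\dot c=\kappa+\alpha\chi$, $\dot J=\chi$, and
\begin{align}
\dot P&=\frac{c\chi}{\kappa D},&
\ddot P&\ge\frac{\Gamma+2\chi}D,\label{Pdot}\\
\dot R&=-\frac JE,&
\ddot R&\ge\frac{\Gamma+J(2c-\alpha J)|\beta|^2}E\qquad\text{where }Y>0.\label{Rdot}
\end{align}
Moreover $P_{\zeta\zeta}+\alpha P_\zeta\otimes P_\zeta\ge0$, and
$P_\zeta=\ell_\zeta$ where $y=0$. At a given jet, the $\zeta$-Hessian of $e^{MP}$
is positive definite for large $M$ if $y\ne0$. The same holds for $e^{MR}$ if
$Y>0$.
\end{lem}

\begin{proof}
Note that $x\cdot b=\alpha(1+\chi)$. Along \eqref{curve}, up to $O(s^3)$, we have
\begin{gather*}
|x(s)|^2=|x|^2+2cs+(1+2\alpha+2\alpha\chi)s^2,\qquad
|\zeta(s)|^2=|\zeta|^2(1+\alpha|\beta|^2s^2),\\
x(s)\cdot\zeta(s)=|\zeta|\big(c+(\kappa+\alpha\chi)s\big).
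\end{gather*}
This gives $\dot c$ and $\dot J$. It also gives
$\ell(s)=\ell+\frac12|\beta|^2s^2$ and
\begin{align*}
D(s)&=D-\frac{2c\chi}\kappa s
 +\Big(1-\frac\alpha\kappa\chi^2+\frac{c^2}\kappa|\beta|^2\Big)s^2,\\
E(s)&=E+2Js+\big(1+2\chi+(E-Y)|\beta|^2\big)s^2 .
\end{align*}
The formulas for $\dot P$ and $\dot R$ follow. So do the inequalities
$\ddot P\ge(|y|^2|\beta|^2-1)/D$ and $\ddot R\ge(Y|\beta|^2-1-2\chi)/E$, which
are those in \eqref{Pdot} and \eqref{Rdot}.

Now keep $x$ fixed and move only $\zeta$ as in \eqref{curve}. The coefficient of
$s^2$ in $D$ is then $(c^2|\beta|^2-\alpha(y\cdot\beta)^2)/\kappa$. So the second
derivative of $P$ is at least $|y|^2|\beta|^2/D$. The function $e^{\alpha P}$ is
homogeneous of degree one in $\zeta$. Its $\zeta$-Hessian is therefore
nonnegative, with kernel $\R\zeta$ if $y\ne0$. Since $P_\zeta\cdot\zeta\ne0$, and
$D_\zeta=0$ where $y=0$, the claims on $P$ follow. The claim on $R$ holds because
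$\partial R/\partial\ell>0$ and $\ell_{\zeta\zeta}$ is positive definite on
$\ker\ell_\zeta=\nu^\perp$.
\end{proof}

We call a jet with $y=0$ a \emph{tip}, positive or negative according to the sign
of $c$. Away from the tips, $\Gamma=|y|^2|\beta-\beta_0|^2$ with
$\beta_0=y/|y|^2$. Let $\X$ be the vector field on $\{y\ne0\}$ given by the
velocity of the test curve with $\beta=\beta_0$.

Along an orbit of $\X$ we have $\chi=0$. So $\ell$, $P$, $D$ and $J$ are
constant, while $c$ increases at speed $\kappa$ from $-\sqrt{\kappa D}$ to
$\sqrt{\kappa D}$. The vectors $x$ and $\nu$ stay in a fixed plane, in which
$\nu$ turns monotonically through the angle
\begin{equation}\label{angle}
\frac{\sqrt\alpha}\kappa\int_{-\sqrt{\kappa D}}^{\sqrt{\kappa D}}
\frac{dc}{\sqrt{D-c^2/\kappa}}=\pi\sqrt{\alpha/\kappa}\in(0,\pi).
\end{equation}
Thus the closure of an orbit joins a negative tip to a positive tip. We call it
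an \emph{arc}.

\begin{lem}\label{contact}
Let $\G$ be a limit solution in $\Omega$, and let
$U\subset\Omega\setminus\{0\}$ be open. Suppose that $\Theta\le1$ at all jets of
$\G$ over $U$, and that the set $\mathcal E$ of those with $\Theta=1$ is
nonempty. Suppose also that $\mathcal E$ is compact or that
$U=\R^n\setminus\{0\}$. Put $\A=\mathcal E\cap\{P=0\}$. Then $\A$ contains an
arc, $J=0$ on $\A$, and every jet of $\A$ which is not a tip lies on an arc
contained in $\A$.
\end{lem}

For the proof we need a local statement.

\begin{lem}\label{local}
Let $\G$ be a limit solution and let $\mathcal O$ be an open set of jets with
$x\in\Omega\setminus\{0\}$ and $\zeta\ne0$. For $\Psi=P$ or $R$ write
$\Z_\Psi=\G\cap\mathcal O\cap\{\Psi=0\}$.
\begin{enumerate}
\item[\rm(a)] Suppose that $P\le0$ on $\G\cap\mathcal O$. Then an integral curve
of $\X$ in $\mathcal O\cap\{c\ne0\}$ which meets $\Z_P$ lies in $\Z_P$.
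\item[\rm(b)] Suppose that $Y>0$ in $\mathcal O$ and $R\le0$ on
$\G\cap\mathcal O$. Then $J=0$ on $\Z_R$, and an integral curve of $\X$ in
$\mathcal O$ which meets $\Z_R$ lies in $\Z_R$.
\item[\rm(c)] Suppose that $P\le0$ on $\G\cap\mathcal O$, and let $\xi\in\Z_P$ be
a tip. If $f$ is smooth and $f_{\zeta\zeta}(\xi)$ is positive definite on
$\ker\ell_\zeta$, then $f|_{\Z_P}$ has no local maximum at $\xi$. In particular,
$\xi$ is a limit of jets of $\Z_P$ which are not tips.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Psi$ be $P$ or $R$, and let a smooth function $f$ have a local maximum on
$\Z_\Psi$ at $\xi$. Subtracting $|\cdot-\xi|^4$, we make the maximum strict. Fix
$M>0$ and let $\xi_\epsilon$ maximize $e^{M\Psi}+\epsilon f$ on the part of $\G$
in a small closed ball about $\xi$. Then $f(\xi_\epsilon)\ge f(\xi)$ and
$\Psi(\xi_\epsilon)\to0$ as $\epsilon\downarrow0$. Hence $\xi_\epsilon\to\xi$. If
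the $\zeta$-Hessian of $e^{M\Psi}+\epsilon f$ is positive definite at
$\xi_\epsilon$, Lemma \ref{maxp} gives $\beta_\epsilon$ for which
\begin{equation}\label{pert}
|\dot\Psi|\le C\epsilon|\dot f|,\qquad
Me^{M\Psi}\ddot\Psi+\epsilon\ddot f\le0\qquad\text{at }\xi_\epsilon .
\end{equation}

We first prove (a) and (b). In case (a) we only consider jets $\xi$ with $c\ne0$
and $y\ne0$. In both cases choose $M$ so that $e^{M\Psi}$ has positive definite
$\zeta$-Hessian at $\xi$. In case (b), Lemma \ref{maxp} applied to $e^{MR}$ gives
$\dot R=0$. So $J=0$ and $|y|^2=Y>0$ on $\Z_R$.

For small $\epsilon$, the second derivative of $e^{M\Psi}+\epsilon f$ along a
test curve is at least $C^{-1}|\beta|^2-C$. Hence $\beta_\epsilon$ is bounded by
a constant independent of $f$. For such $\beta$ and near $\xi$, formulas
\eqref{Pdot} and \eqref{Rdot} give
\[
\ddot\Psi\ge C^{-1}|\beta-\beta_0|^2-C|\dot\Psi| .
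\]
Together with \eqref{pert} this yields
$C^{-1}|\beta_\epsilon-\beta_0|^2+\epsilon\ddot f\le C\epsilon|\dot f|$.
Therefore $\beta_\epsilon\to\beta_0(\xi)$, and $\ddot f\le C|\dot f|$ at $\xi$
for $\beta=\beta_0$, with $C$ independent of $f$. Applied to $e^{\lambda f}$,
this reads $\lambda\dot f^2+\ddot f\le C|\dot f|$. Letting $\lambda\to\infty$ we
get $\X f(\xi)=\dot f=0$. Bony's theorem now gives (a) and (b).

For (c), suppose that $f$ has a local maximum at $\xi$, and take $M=\alpha+1$. By
Lemma \ref{ident}, $(e^{MP})_{\zeta\zeta}\ge Me^{MP}P_\zeta\otimes P_\zeta$, and
$f_{\zeta\zeta}+\lambda P_\zeta\otimes P_\zeta$ is positive definite near $\xi$
for large $\lambda$. So \eqref{pert} holds for small $\epsilon$. Since $c\ne0$ at
$\xi$, \eqref{Pdot} gives
\[
|\chi|\le C\epsilon(1+|\beta_\epsilon|),\qquad
\ddot P\ge-C\epsilon(1+|\beta_\epsilon|).
\]
On the other hand $\ddot f\ge C^{-1}|\beta_\epsilon|^2-C$. Thus \eqref{pert}
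bounds $\beta_\epsilon$, and so $\chi\to0$. But $y\to0$, so
$\chi=y\cdot\beta_\epsilon-1\to-1$. This is a contradiction. For the last
assertion take $f=|y|^2$. At a tip its $\zeta$-Hessian on $\ker\ell_\zeta$ is the
form $2c^2|\beta|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{contact}]
Under either assumption, an orbit of $\X$ cannot reach $\partial U$ while it
stays in $\mathcal E$.

First let $\xi\in\mathcal E$ have $Y>0$ and $R=0$. By Lemma \ref{local}(b),
$J=0$. Along the orbit of $\xi$ we therefore have $Y=|y|^2>0$ and $R=P$. By the
same lemma, the arc through $\xi$ lies in $\A$.

Next let $\xi\in\A$ not be a tip. By Lemma \ref{local}(a), we can follow its
orbit within $\A$ to a jet with $c=0$. There $D=|x|^2/\alpha$, so \eqref{Rgrad}
and $R\le0$ force $t=0$ and $R=0$. In particular $Y>0$, and the first case
applies. Hence the arc through $\xi$ lies in $\A$, and $J(\xi)=0$. By Lemma
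\ref{local}(c), $J=0$ at the tips of $\A$ too, and $\A$ contains an arc as soon
as it is nonempty.

It remains to find a jet of $\A$ when $\mathcal E$ contains a jet
$(x_0,t,\zeta)$ with $R=0$ and $|x_0||\zeta|\le\kappa|t|$. By \eqref{Rval},
$|u|\le A|x|^\kappa$ in $U$, with equality at $x_0$. For the appropriate sign,
$\pm u_j-A|x|^\kappa-|x-x_0|^2$ then has local maxima at points tending to $x_0$.
So $\G$ contains the jet of $\pm A|x|^\kappa$ at $x_0$. It is a tip with $P=0$.
\end{proof}

For a limit solution define
\[
N_\alpha(z,r)=\max\{\Theta(x-z,t-u(z),\zeta):(x,t,\zeta)\in\G,\ |x-z|=r\}.
\]
By \eqref{compare},
\begin{equation}\label{NL}
\alpha^{\alpha/2}L(z,r)\le r^\alpha N_\alpha(z,r)\le\kappa^{1+\alpha/2}L(z,r).
\end{equation}

\begin{cor}\label{mono}
If $0<\alpha<\alpha(z)$, then $N_\alpha(z,r)$ is nondecreasing for
$0<r<\operatorname{dist}(z,\partial\Omega)$. If $\alpha>\alpha(z)$, then it is
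nonincreasing for small $r$.
\end{cor}

\begin{proof}
Take $z=0$ and $u(0)=0$, and write $N(r)=N_\alpha(0,r)$. We claim that
\begin{equation}\label{three}
N(r)\le\max\{N(r_1),N(r_2)\}\qquad\text{for }r_1<r<r_2 .
\end{equation}
Otherwise, after multiplying $u$ by a constant, Lemma \ref{contact} applies in
the open annulus, and $\A$ is compact. The function $\ell$ is constant on arcs,
so its maximum on $\A$ is attained at a tip. This contradicts Lemma
\ref{local}(c).

If $\alpha<\alpha(0)$, then $N(r_1)\to0$ as $r_1\to0$, and \eqref{three} gives
the first assertion. If $\alpha>\alpha(0)$, then $N$ is unbounded near $0$.
Choose $\rho<r_2$ with $N(\rho)>N(r_2)$. For $r'<r<\rho$, \eqref{three} gives
first $N(r)\ge N(\rho)>N(r_2)$ and then $N(r')\ge N(r)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dimension}]
Let $Z=\{0<\alpha(z)<\infty\}$, and suppose that $\HH^d(Z)>0$ for some $d>n-2$.
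For rational numbers $0<\alpha^-<\alpha^+$ and $\rho>0$, let
$Z(\alpha^-,\alpha^+,\rho)$ be the set of $z$ such that
$\alpha^-<\alpha(z)<\alpha^+$ and, on $(0,\rho)$, the function
$N_{\alpha^-}(z,\cdot)$ is nondecreasing and $N_{\alpha^+}(z,\cdot)$ is
nonincreasing. For any set $S\subset\R^n$ one has
\[
\limsup_{r\to0}r^{-d}\HH^d_\infty(S\cap\overline B(z,r))>c_d>0
\qquad\text{for $\HH^d$-a.e. }z\in S;
\]
see \cite[2.10.19]{Fe1}. Choose $z\in Z$ which has this property for each of the
countably many sets $Z(\alpha^-,\alpha^+,\rho)$ containing it, and put
$\alpha=\alpha(z)$. By Corollary \ref{mono}, there are sets
$Z_i=Z(\alpha_i^-,\alpha_i^+,\rho_i)$ containing $z$, with
$\alpha_i^\pm\to\alpha$. Choose $r_i\to0$ with $r_i<\rho_i/i$ and
$\HH^d_\infty(Z_i\cap\overline B(z,r_i))\ge c_dr_i^d$.

Rescale $\G$ by $u\mapsto[u(z+r_i\,\cdot)-u(z)]/[r_iL(z,r_i)]$. By \eqref{NL} and
the monotonicity of $N_{\alpha_i^+}(z,\cdot)$, the rescaled sets are locally
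bounded. A subsequence converges to a limit solution $\G'$ in $\R^n$, for which
$N_\alpha(0,1)>0$. We may also assume that the sets
$r_i^{-1}(Z_i-z)\cap\overline B_1$ converge to a compact set $S$ containing $0$.
Every open cover of $S$ eventually covers these sets, so
$\HH^d_\infty(S)\ge c_d$.

From now on $N_\alpha$ refers to $\G'$. Let $w\in S$ and $r\ne r'$. A jet of
$\G'$ over $\partial B(w,r)$ is a limit of rescaled jets. Apply to these the
monotonicity for $\alpha_i^-$ if $r<r'$, and for $\alpha_i^+$ if $r>r'$, at
centers tending to $w$. Maximizing jets over the spheres of radius $r'$
subconverge to a jet of $\G'$. We obtain $N_\alpha(w,r)\le N_\alpha(w,r')$. So
$N_\alpha(w,\cdot)$ is a constant $N(w)$.

This constant does not depend on $w\in S$. Indeed, take maximizing jets over
$\partial B(w,r)$ and bring them to the unit sphere by \eqref{scale}. They then
lie in a fixed compact set, and a change of center from $w$ to $w'$ moves them by
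$o(1)$ as $r\to\infty$. Hence $N(w')\ge N(w)$ for all $w,w'\in S$. We normalize
so that $N\equiv1$ on $S$.

By Lemma \ref{contact}, for each $w\in S$ there is an arc in $\G'$, relative to
the center $w$, on which $P=0$. Its tips lie over points $w+\rho\theta^\pm_w$,
with $|\theta_w^\pm|=1$, and have $\nu=\pm\theta_w^\pm$. By \eqref{angle}, the
angle between $\theta_w^+$ and $\theta_w^-$ is $\pi-\pi\sqrt{\alpha/\kappa}$. Let
$w+v\in S$. At these two jets, $P\le0$ relative to the center $w+v$. This means
that
\[
\frac{|v|^2-(v\cdot\theta_w^\pm)^2}\alpha
+\frac{(\rho-v\cdot\theta_w^\pm)^2}\kappa\ge\frac{\rho^2}\kappa,
\qquad\text{and hence}\qquad v\cdot\theta_w^\pm\le C_w|v|^2 .
\]

Given $\eta>0$, split $S$ into countably many pieces $S'$ with the following two
properties. First, $C_w\operatorname{diam}S'\le\eta$ for $w\in S'$. Second, the
vectors $\theta_w^\pm$, $w\in S'$, lie within $\eta$ of those at one fixed point
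of $S'$, which we call $\theta^\pm$. Using the last inequality at both $w$ and
$w'$, we get
\[
|(w-w')\cdot\theta^\pm|\le2\eta|w-w'|\qquad\text{for }w,w'\in S'.
\]
If $\eta$ is small in terms of $\alpha$, the orthogonal projection onto
$\{\theta^+,\theta^-\}^\perp\cong\R^{n-2}$ is therefore bi-Lipschitz on $S'$.
Hence $\HH^d(S)=0$, a contradiction.
\end{proof}

For Lemma \ref{decay} we need two Liouville-type statements.

\begin{lem}\label{gap}
Let $0<\alpha<1/3$. If a limit solution $\G$ in $\R^n$ satisfies
$|\zeta|\le|x|^\alpha$ at all its jets, then $\zeta=0$ on $\G$.
\end{lem}

\begin{proof}
Suppose not, and take $u(0)=0$. By \eqref{compare}, $0<\sup_\G\Theta<\infty$. Use
\eqref{scale} to bring a maximizing sequence over the unit sphere, pass to a
limit, and multiply by a constant. We may thus assume that Lemma \ref{contact}
applies with $U=\R^n\setminus\{0\}$.

Take any positive tip and any negative tip of $\A$, lying over
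$\rho^\pm\theta^\pm$ with $|\theta^\pm|=1$. Since $P=J=0$ there, we have
$u(\rho^\pm\theta^\pm)=\pm A(\rho^\pm)^\kappa$. By \eqref{radial}, the derivative
of $u$ along any ray is at most $\kappa Ar^\alpha$ in absolute value. Hence
$u(r\theta^\pm)=\pm Ar^\kappa$ for $r\le\rho:=\min\rho^\pm$.

Use polar coordinates $(r,\varphi)$ in a plane containing $\theta^\pm$, so that
$\theta^+$ and $\theta^-$ have angles $0$ and $\varphi_1\in(0,\pi]$. For each
$x\ne0$ the set $\{\zeta:e^{\alpha P}\le1\}$ is convex, and is invariant under
the orthogonal maps fixing $x$. Passing to the limit from the restrictions of the
$u_j$ to the plane, we get
\[
(\partial_ru,\ r^{-1}\partial_\varphi u)\in r^\alpha\mathcal C
\qquad\text{a.e. in the plane}.
\]
Here $\mathcal C$ is the convex set bounded by the curve
\[
\vartheta\mapsto(\alpha+\cos^2\vartheta)^{-\kappa/2}
\big(\sqrt\kappa\cos\vartheta,\ \sqrt\alpha\sin\vartheta\big).
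\]
Let $F(\varphi)$ be a uniform limit, along some $T\to\infty$, of
$\frac1T\int_{\rho e^{-T}}^\rho r^{-\kappa}u(r,\varphi)\frac{dr}r$. Averaging the
inclusion and integrating by parts in $r$, we find
$(\kappa F,F')\in\mathcal C$ a.e. Also $F(0)=A$ and $F(\varphi_1)=-A$. Write the
upper boundary of $\mathcal C$ as $\{(\kappa s,\Phi(s)):|s|\le A\}$. Then
$|F'|\le\Phi(F)$, and so
\[
\varphi_1\ge\int_{-A}^A\frac{ds}{\Phi(s)}
=\sqrt{\frac\alpha\kappa}\int_0^\pi
\frac{\sin^2\vartheta\,d\vartheta}{\alpha+\cos^2\vartheta}
=\pi-\pi\sqrt{\frac\alpha\kappa}.
\]

Since $\alpha<1/3$, we have $\sqrt{\alpha/\kappa}<1/2$. So the directions
$\nu^\pm=\pm\theta^\pm$ of any positive and any negative tip of $\A$ satisfy
\[
\nu^+\cdot\nu^-\ge\cos(\pi\sqrt{\alpha/\kappa})>0 .
\]
The same inequality holds between the closed convex hulls of these two nonempty
families. Hence $0$ is not in the closed convex hull of their union. There are
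therefore a unit vector $v$ and $\eta>0$ with $\nu\cdot v\ge\eta$ at all tips of
$\A$. Along an arc in $\A$, $\nu$ traces a shortest path on the sphere, so
$\nu\cdot v$ is smallest at a tip.

Consider $f=-\nu\cdot v-\frac12\alpha\eta\sqrt{1+\ell^2}$. Its superlevel sets in
$\A$ are compact, since $D=e^{2\ell}$ on $\A$. So $f|_\A$ has a maximum, and the
maximum is attained at a tip. There the $\zeta$-Hessian of $f$ on
$\ker\ell_\zeta$ is at least
$\alpha(\nu\cdot v-\eta/2)|\beta|^2$. This contradicts Lemma \ref{local}(c).
\end{proof}

\begin{lem}\label{flat}
There is no sequence of nonconstant $p_j$-harmonic functions $u_j$ in $\R^n$ such
that $\nabla u_j(0)=0$ and $|\nabla u_j(x)|\le|x|^{\alpha_j}$, where
$p_j\to\infty$ and $0\le\alpha_j\to0$.
\end{lem}

This is the case $\alpha=0$ of Lemma \ref{gap}. It requires an anisotropic
rescaling, and we prove it in the appendix.

\begin{proof}[Proof of Lemma \ref{decay}]
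Fix $\alpha_1\in(\alpha_0,1/3)$. We claim that, for large $p$ and all
$\alpha\in[0,\alpha_1]$, an entire $p$-harmonic function with $\nabla u(0)=0$ and
$|\nabla u|\le|x|^\alpha$ is constant. Otherwise there are counterexamples $u_j$
with $p_j\to\infty$ and $\alpha_j\to\alpha$. By Lemma \ref{flat}, $\alpha>0$.
After scaling we may assume in addition that $|\nabla u_j|\ge1/2$ somewhere on
$\partial B_1$. A limit of the graphs then contradicts Lemma \ref{gap}.

Fix such a large $p$, and let $u$ be as in the lemma. For $s\le0$ put
$\Lambda(s)=\ln\sup_{B(0,e^s)}|\nabla u|$. Suppose that $\Lambda(s)-\alpha_1s$ is
not bounded above. Let $s_\epsilon$ maximize
$\Lambda(s)-\alpha_1s-\epsilon s^2$. Then $s_\epsilon\to-\infty$ as
$\epsilon\to0$, and
\[
\Lambda(s_\epsilon+s)-\Lambda(s_\epsilon)
\le(\alpha_1+2\epsilon s_\epsilon)s+\epsilon s^2\qquad\text{for }s\le-s_\epsilon .
\]
Since $\Lambda$ is nondecreasing,
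$\alpha_1+2\epsilon s_\epsilon\in[0,\alpha_1]$. By Lemma \ref{classical}, the
normalized blow-ups of $u$ at the scales $e^{s_\epsilon}$ subconverge in
$C^1_{\loc}(\R^n)$ to a counterexample to the claim. Hence
$|\nabla u(x)|=O(|x|^{\alpha_1})$.

It follows that $r^{-\alpha_0}\sup_{B_r}|\nabla u|$ attains its maximum on
$(0,1]$. If the lemma were false, these maxima would tend to infinity for some
$u_j$ with $p_j\to\infty$. They would be attained at radii $r_j\to0$. The
normalized blow-ups at the scales $r_j$ would give a limit solution in $\R^n$
with $|\zeta|\le|x|^{\alpha_0}$ everywhere and $|\zeta|=1$ somewhere. This
contradicts Lemma \ref{gap}.
\end{proof}

Lemmas \ref{dimension} and \ref{decay} combine to give a covering of the set
where the gradient is small. Fix $m,q,\sigma$ as in Theorem \ref{thm1}, and put
$k=(m-1)q$. Let $u\in C^1(B_2)$. A \emph{good cover} of a subset of
$\overline B_1$ is a finite cover by open balls $B(z_i,r_i)$, with
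$z_i\in\overline B_1$ and $r_i\le1/4$, such that
\begin{equation}\label{good}
\sum_ir_i^{n-k}\sup_{B(z_i,2r_i)}|\nabla u|^\sigma<\frac12 .
\end{equation}

\begin{lem}\label{cover}
There is $p_0(n,m,q,\sigma)$ with the following property. For each $p\ge p_0$
there are $\delta,\lambda_0>0$ such that, for every $u\in\mathcal S_\delta$, the
set $\overline B_1\cap\{|\nabla u|\le\lambda_0\}$ has a good cover.
\end{lem}

\begin{proof}
We first prove the statement with $\delta=\lambda_0=0$. Suppose that it fails for
$p_j$-harmonic functions $u_j$ with $p_j\to\infty$. Along a subsequence, their
graphs converge to a limit solution in $B_2$, and their critical sets in
$\overline B_1$ converge to a compact set $Z$. By \eqref{range}, we can choose
$\alpha_0\in(0,1/3)$ such that
\[
d:=n-k+\sigma\alpha_0>n-2 .
\]
Lemma \ref{decay} gives $r^{n-k}L(z,2r)^\sigma\le Cr^d$ for $z\in Z$ and
$r\le1/4$. In particular all points of $Z$ have positive order.

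By Lemma \ref{dimension}, the points of $Z$ of finite order form an $\HH^d$-null
set. At a point of infinite order, $r^{n-k}L(z,2r)^\sigma\le r^{n+1}$ for small
$r$. Such points form countably many sets, each $\HH^{n+1}$-null, on each of
which this inequality holds for a common range of $r$. Hence $Z$ is covered by
countably many balls $B(z_i,r_i)$, with $z_i\in Z$ and $r_i\le1/4$, such that
$\sum_ir_i^{n-k}L(z_i,2r_i)^\sigma<1/2$. Finitely many of them suffice. For large
$j$ they form a good cover of the critical set of $u_j$ in $\overline B_1$. This
is a contradiction, and it determines $p_0$.

Now fix $p\ge p_0$. Suppose that the statement fails for some $u_j$ with
$\delta=\lambda_0=1/j$. By Lemma \ref{classical}, a subsequence converges in
$C^1_{\loc}(B_2)$ to some $u\in\mathcal S_0$. For large $j$, a good cover of the
critical set of $u$ in $\overline B_1$ is a good cover, for $u_j$, of
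$\overline B_1\cap\{|\nabla u_j|\le1/j\}$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $p\ge p_0$, and take $\delta$ and $\lambda_0$ from Lemma \ref{cover}. For
$\lambda>0$ put
\[
I(\lambda)=\sup_{u\in\mathcal S_\delta}
\int_{B_1\cap\{|\nabla u|>\lambda\}}|\nabla u|^{\sigma-q}|\nabla^mu|^q\,dx .
\]
This function is nonincreasing, and it is finite by Lemma \ref{classical}.

Let $u\in\mathcal S_\delta$, take a good cover, and put
$L_i=\sup_{B(z_i,2r_i)}|\nabla u|\le1$. If $L_i>0$, the function
$[u(z_i+r_i\,\cdot)-u(z_i)]/(r_iL_i)$ belongs to $\mathcal S_\delta$. So the
integral over $B(z_i,r_i)\cap\{|\nabla u|>\lambda\}$ is at most
\[
r_i^{n-k}L_i^\sigma I(\lambda/L_i)\le r_i^{n-k}L_i^\sigma I(\lambda).
\]
In the rest of $B_1$ we have $|\nabla u|>\lambda_0$. By \eqref{good},
$I(\lambda)\le I(\lambda_0)+\frac12I(\lambda)$. Letting $\lambda\to0$, we obtain
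\begin{equation}\label{Sest}
\int_{B_1\cap\{\nabla u\ne0\}}|\nabla u|^{\sigma-q}|\nabla^mu|^q\,dx
\le2I(\lambda_0)\qquad\text{for all }u\in\mathcal S_\delta .
\end{equation}
Scaling gives \eqref{main}.

To get \eqref{reg}, take a smooth function $\psi$ which is $0$ on $[0,1]$ and $1$
on $[2,\infty)$, and put $\psi_\lambda=\psi(|\nabla u|/\lambda)$. For $s>0$, the
fields $\psi_\lambda|\nabla u|^{s-1}\nabla u$ are smooth and converge locally
uniformly to $|\nabla u|^{s-1}\nabla u$. Their derivatives are bounded by
$C|\nabla u|^{s-1}|\nabla^2u|$ and vanish on the critical set. Using \eqref{main}
with $m=2$ and $q=\sigma=3-\varepsilon$, we get
$u\in W^{2,3-\varepsilon}_{\loc}$, and $\nabla^2u=0$ a.e. on the critical set.
The estimate with $m=q=2$ and $\sigma=\varepsilon$ implies the one for every
larger $\sigma$. Taking $\sigma=2s=p-\gamma+2$, we get the last assertion of
\eqref{reg}.

Finally, the smooth fields $\psi_\lambda\nabla^2u$ converge to $\nabla^2u$ in
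$L^1_{\loc}$. Their derivatives are bounded by
$C(|\nabla^3u|+|\nabla u|^{-1}|\nabla^2u|^2)$. With $q_1=\frac65-\varepsilon$,
both triples $(m,q,\sigma)=(3,q_1,q_1)$ and $(2,2q_1,q_1)$ satisfy \eqref{range}.
Hence $u\in W^{3,q_1}_{\loc}$. We let $p_0(n,\varepsilon)$ be the largest of the
four thresholds used.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Use normal coordinates at $z\in K$, dilated by $1/r$. If $r_0$ is small, the
metric and the weight satisfy \eqref{close}, even on $B_4$, for each of the four
triples above. So a weighted $p$-harmonic function, once normalized, satisfies
\eqref{Sest}. Covariant derivatives differ from coordinate derivatives by terms
of lower order. The truncation argument above then gives \eqref{reg}. With
$s=(p-\gamma+2)/2$, it also shows that the mean of
$|\nabla(|\nabla w|^{s-1}\nabla w)|^2$ over $B(z,r)$ is at most
$Cr^{-2}\sup_{B(z,2r)}|\nabla w|^{2s}$.

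Let $w>0$. By Harnack's inequality and the interior gradient estimate, $w$ is
comparable to $w(z)$ and $|\nabla w|\le Cw(z)/r$ in $B(z,2r)$. Since
$|\nabla\ln w|^{s-1}\nabla\ln w=w^{-s}|\nabla w|^{s-1}\nabla w$, the product rule
gives \eqref{lnw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We first recall the uniform gradient bound. Let $p\ge n$, let $v>0$ be
$p$-harmonic near $\overline B_1$, and put $\eta=1-|x|^2$. Then
$\LL\ln\eta\ge-(p-2)|b|^2-12(p-1)\eta^{-2}$ and
$\LL\ln v=-(p-1)|\nabla\ln v|^2$. By \eqref{logv}, at a positive maximum of
$\eta|\nabla\ln v|$ this quantity is at most $\sqrt{12}$. Hence every
$p$-harmonic function $v$ with $p\ge n$ satisfies
$|\nabla v(z)|\le4r^{-1}\osc_{B(z,r)}v$.

Let $u$ be $\infty$-harmonic in $\Omega$, and let $B\Subset\Omega$ be a ball. The
$p$-harmonic functions in $B$ with boundary values $u$ converge uniformly to $u$
\cite{BDM,Je}. By the gradient bound, a subsequence defines a limit solution in
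$B$, and $L(z,r)\le4r^{-1}\osc_{B(z,3r)}u$. Since $u\in C^{1,\alpha}_{\loc}$ for
some $\alpha>0$ (see \cite{ES} for $n=2$ and \cite[Theorem 1.1]{OA} for $n\ge3$),
every critical point of $u$ in $B$ has positive order.

Suppose that $z$ has infinite order, and let
$r<\rho<\operatorname{dist}(z,\partial B)$. Corollary \ref{mono} and \eqref{NL}
give
\[
L(z,r)\le\sqrt e\,(1+\alpha)(r/\rho)^\alpha L(z,\rho)\qquad\text{for all }\alpha>0 .
\]
So $u$ is constant in the largest ball about $z$ contained in $B$. Conversely, a
point near which $u$ is constant has infinite order. The set of such points is
therefore open and closed in $\Omega$. It is empty, since $u$ is nonconstant.
Thus all critical points have finite order, and Lemma \ref{dimension} applies.
\end{proof}

We close by comparing the argument with the earlier ones.

\begin{rem}
(i) The proofs of \eqref{known} in \cite{DPZZ,Sa,LZZ} integrate a pointwise
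inequality for $\nabla^2u$. In the notation of Theorem \ref{thm1} they treat
$m=q=2$ and $\sigma>(p-1)\frac{n-2}{n-1}$. This threshold is dictated by the
radial solution, and for $n\ge3$ it grows linearly in $p$. Here the threshold
depends only on the size of the critical set of a limit solution and on the order
of vanishing there. It tends to $0$ as $p\to\infty$.

(ii) Neither of the functions $P$ and $R$ suffices alone in our argument. At
$c=0$ the condition $\dot P=0$ does not control the term $2\chi$ in \eqref{Pdot}.
At the tips, $R$ loses its convexity in $\zeta$. Lemma \ref{contact} passes from
one function to the other at exactly these two places.
\end{rem}

\appendix
\section{Proof of Lemma \ref{flat}}

Suppose that such a sequence exists, and take $u_j(0)=0$. The $u_j$ are not
affine, so Lemma \ref{mwz} gives
\begin{equation}\label{palpha}
p_j\alpha_j\to\infty .
\end{equation}
In particular $\alpha_j>0$ for large $j$. We drop the index $j$, and form the
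quantities of Section 3 with $\alpha=\alpha_j$. The symbols $o(\cdot)$ refer to
$j\to\infty$. Below we only use that $u$ is nonconstant and that
$|x|^{-\alpha}|\nabla u|$ is bounded. These properties survive rotations,
multiplication by constants and \eqref{scale}.

\medskip\noindent\emph{Step 1. Stretched limits.}
Write $x=(x',x_n)$, and introduce coordinates $(X,\tau,\phi,\omega,\mu)$ on jets
by
\[
x=(\sqrt\alpha X,\tau),\qquad t=\tau+\alpha\phi,\qquad
\zeta=(\sqrt\alpha\,\omega,1+\alpha\mu).
\]
In these coordinates, as $\alpha\to0$, the functions $\ell,c,y,J$ converge
locally uniformly to
\[
\ell=\mu+\tfrac12|\omega|^2,\qquad c=\tau,\qquad y=X-\tau\omega,\qquad
J=X\cdot\omega+\tau\mu-\tau-\phi .
\]
The limits of $D,E,Y$ are given by the last expressions in \eqref{DEY}, with
$\alpha=0$ and $\kappa=1$. In particular
$E=|X|^2-\tau^2-2\tau\phi+2\tau^2\ell$. We define $P$ and $R$ by \eqref{PR},
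where $D>0$ and $Y>0$ respectively. The test curves converge to
\[
s\mapsto\big(X+s\omega+s^2\beta,\ \tau+s,\
\phi+s(\mu+|\omega|^2)+s^2\omega\cdot\beta,\ \omega+s\beta,\
\mu-s\,\omega\cdot\beta\big),\qquad\beta\in\R^{n-1}.
\]

Along these curves $\ell(s)=\ell+\frac12|\beta|^2s^2$, $y(s)=y-s\tau\beta$ and
$J(s)=J+\chi s+O(s^3)$. Also $P$ is affine in $\mu$, with $P_\mu=1$ and
$P_{\omega\omega}\ge|y|^2/D$, and $\partial R/\partial\ell=Y/E$. So Lemma
\ref{ident} holds with $\alpha=0$ and with $(\omega,\mu)$ in place of $\zeta$.
Tips, the field $\X$ and arcs are defined as before. Along an arc $y$ keeps its
direction, and $\omega$ runs through a straight segment of length $\pi$.

Let $\G$ be a Kuratowski limit of the graphs of $u$ plus constants, written in
the new coordinates. We call it a \emph{stretched limit}. No local boundedness is
assumed. We check that Lemma \ref{maxp} holds for $\G$.

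Let $T$ be the linear part of the change of coordinates, and consider local
maxima $\xi_j\to\xi$ as in that lemma. Every unit vector $v\perp\nu$ has last
component $O(\sqrt\alpha)$. Hence the $(X,\tau,\phi)$-components of $TV_\nu$ and
of $\sqrt\alpha\,TV_{v_i}$ are bounded, and $T(b,0,0)=O(|\beta|)$, where
$b=\sqrt\alpha\beta$. The $(\omega,\mu)$-component of $\sqrt\alpha\,TV_{v_i}$ has
length at least $|Hv_i|$. That of $TV_\nu$ has length at least
$|\nabla u||\beta|$. So \eqref{chain} and \eqref{palpha} give
\[
|TV_\nu|^2+\frac1{(p-1)\alpha}\sum_i|Hv_i|^2\le C .
\]
Thus $\beta$ is bounded, and \eqref{trace} gives
$|a|/\alpha\le C(p\alpha)^{-1/2}\to0$. It follows that $TV_\nu$ and $2T(b,0,0)$
subconverge to the velocity and the acceleration of a limiting test curve. After
division by $p-1$, the terms with $V_{v_i}$ in \eqref{chain} are at least
$-C/(p\alpha)$. This proves Lemma \ref{maxp} for $\G$.

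The proof of Lemma \ref{local} is local in the space of jets, and it uses only
Lemmas \ref{maxp} and \ref{ident}. So Lemma \ref{local} holds for stretched
limits, with $\mathcal O\subset\{D>0\}$.

\medskip\noindent\emph{Step 2. We show that
$\sup_{\G(u)}P\le\sup_{\G(u)}R+o(1)$.}
Otherwise, along a subsequence and after multiplying $u$ by a constant, we have
$\sup P=0$ and $R\le-\eta$ for a fixed $\eta>0$. Choose jets with $P\to0$. By
\eqref{scale} and a rotation we may assume that they have $\zeta=e_n$. Then
$D\to1$, so their coordinates $(X,\tau)$ are bounded. Add a constant to $u$ so
that $\phi=0$ at these jets, and take a stretched limit $\G$. Since $P$ does not
involve $t$, we have $P\le0$ on $\G$, with equality somewhere. By Lemma
\ref{local}(c) and (a), there is $\xi\in\G$ with $P=0$ and $\tau=0$.

The function $e^P-|\tau|-|\cdot-\xi|^4$, formed with the limiting $P$, has a
strict local maximum on $\G$ at $\xi$. So it has local maxima on the
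approximating graphs at points $\xi_j\to\xi$. Suppose that $\pm\tau>0$ at
infinitely many $\xi_j$. Then Lemma \ref{maxp} applies to
$\Psi=e^P\mp\tau-|\cdot-\xi|^4$. This is impossible, because $\dot P=0$ and
$\dot\tau=1$ at $\xi$ for every $\beta$.

Hence $\tau=0$ at $\xi_j$ for large $j$, and there $|x|^2/\alpha=|X|^2$.
Inequality \eqref{Rgrad} holds for every value of $t$. So at the corresponding
jets of the original $u$,
\[
R\ge\ell-\ln|X|\to P(\xi)=0 .
\]
This contradicts $R\le-\eta$.

\medskip\noindent\emph{Step 3. A stretched limit which contains an arc.}
For fixed $j$, the rescalings \eqref{scale} of $u$ are precompact in
$C^1_{\loc}(\R^n)$ by Lemma \ref{classical}. Replacing $u$ by a limit of them and
multiplying by a constant, we may assume that $R\le0$ on $\G(u)$, with equality
at a jet $(x,t,\zeta)$. By Step 2,
\begin{equation}\label{Psmall}
P\le o(1)\qquad\text{on }\G(u).
\end{equation}
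If $|x||\zeta|\le\kappa|t|$, then \eqref{Rval} shows that $|u|$ touches
$A|\cdot|^\kappa$ from below at $x$. The jet is then a tip with $J=Y=0$. So in
all cases $\zeta\ne0$ and $Y\ge0$, and we may arrange that $\zeta=e_n$. Then
$E=1$ and $Y=1-\kappa t^2\in[0,1]$. We claim that
\begin{equation}\label{JY}
|J|\le CY\qquad\text{at this jet}.
\end{equation}

We may assume that $Y>0$. Then
$G=\alpha|\nabla u|^{2/\alpha}+\kappa u^2|\nabla u|^{-2}-|x|^2$ has the local
maximum $0$ at $x$. The condition $\nabla G=0$ reads $x=\kappa t\nu+Y(a\nu+b)$.
Together with $|x|^2=\alpha Y+\kappa^2t^2$, it gives
\[
\alpha J=Ya,\qquad x\cdot b=Y|b|^2\le\alpha-2\kappa ta .
\]
By the chain rule, \eqref{logv} and $\LL|x|^2=2(n+p-2)+4(p-2)x\cdot b$, we obtain
\begin{align*}
0\ge\LL G&\ge(p-1)\Big(\frac{4a^2}\alpha-8\kappa ta+2\alpha-2Y|b|^2\Big)-2(n-1)\\
&\ge4(p-1)\Big(\frac{a^2}\alpha-\kappa ta\Big)-2(n-1).
\end{align*}
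By \eqref{palpha}, $|a|\le C\alpha$. This proves \eqref{JY}.

At our jet, $\omega=0$ and $\mu=0$. The remaining coordinates satisfy
$\tau=c=\kappa t+\alpha J$, $\phi=-t-J$ and $|X|^2=Y-J(2c-\alpha J)$, so they are
bounded. Take a stretched limit $\G$ of the graphs of $u$, this time adding no
constants, such that these jets converge to some $\xi\in\G$. On $\G$ we have
$P\le0$ by \eqref{Psmall}, and $R\le0$ where $Y>0$. At $\xi$ we have $\ell=0$ and
$E=1$. Also $J(\xi)=0$: this follows from \eqref{JY} if $Y(\xi)=0$, and from
Lemma \ref{local}(b) if $Y(\xi)>0$. Hence $D=1$ at $\xi$, and
$\A=\G\cap\{P=0\}$ is nonempty.

By Lemma \ref{local}(a), a jet of $\A$ which is not a tip flows within $\A$ to a
jet with $\tau=0$. There $Y=E=D$ and $R=0$. By Lemma \ref{local}(b), $J=0$ and
the whole arc lies in $\A$. Together with Lemma \ref{local}(c), this gives all
the conclusions of Lemma \ref{contact} for $\A$.

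\medskip\noindent\emph{Step 4. The contradiction.}
Take a positive tip and a negative tip of $\A$, with coordinates $\tau^\pm$ and
$\omega^\pm$. We claim that
\begin{equation}\label{eight}
|\omega^+-\omega^-|\le8 .
\end{equation}
The two tips are limits of jets of $u$ over points $x^\pm$, at which $P$, $J$ and
$y$ tend to $0$. At these jets $|c|=|x|+o(\alpha)$ and
$|\zeta|=|x|^\alpha+o(\alpha)$. Hence
$u(x^\pm)=\pm|x^\pm|^\kappa/\kappa+o(\alpha)$. By \eqref{radial} and
\eqref{Psmall}, $|\partial_ru|\le(1+o(\alpha))r^\alpha$. Put
$\theta^\pm=x^\pm/|x^\pm|$, and fix $0<\rho<\min|\tau^\pm|$. Integrating along
the two rays, we get
\begin{equation}\label{chord}
u(\rho\theta^+)-u(\rho\theta^-)\ge2\rho^\kappa/\kappa-o(\alpha).
\end{equation}

Let $\eta=|\theta^++\theta^-|/2$, and let $v$ be the direction of the segment
from $\rho\theta^-$ to $\rho\theta^+$. This segment has length
$2\rho\sqrt{1-\eta^2}$ and lies at distance $\rho\eta$ from the origin. At a
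noncritical point on it, write $s=|\nu-v|$. Then $\sqrt\alpha|y|\le\rho(\eta+s)$,
and so $\sqrt D\le\rho(1+(\eta+s)/\sqrt\alpha)$. By \eqref{Psmall}, for large $j$,
\[
\nabla u\cdot v\le\rho^\alpha\exp\big(\sqrt\alpha(\eta+s)-\tfrac12s^2+o(\alpha)\big)
\le\rho^\alpha\exp(\sqrt\alpha\,\eta+\alpha).
\]
Integrating over the segment and comparing with \eqref{chord}, we find
$\frac12\eta^2\le\sqrt\alpha\,\eta+3\alpha$. Hence $\eta\le4\sqrt\alpha$. The
first $n-1$ components of $\theta^\pm/\sqrt\alpha$ converge to $\pm\omega^\pm$,
and \eqref{eight} follows.

Since $\A$ has tips of both signs, \eqref{eight} shows that $\omega$ is bounded
on the tips of $\A$, and hence on $\A$. Consider
$f=|\omega|^2-\sqrt{1+\ell^2}$. Its superlevel sets in $\A$ are compact, because
$D=e^{2\ell}$ and $J=0$ there. So $f|_\A$ has a maximum. On an arc $\ell$ is
constant and $\omega$ runs through a segment, so the maximum is attained at a
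tip. The Hessian of $f$ in $(\omega,\mu)$, restricted to the kernel of $d\ell$,
is at least $|\beta|^2$. This contradicts Lemma \ref{local}(c) and completes the
proof. \qed

\end{document}
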